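\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}\newcommand{\bV}{\mathbb V}\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\fM}{\mathfrak M}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

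\begin{document}

\title[Equivariant Indices for Gauge Theories with Matter]
{String Partition Functions as Equivariant Indices for Symplectic and Orthogonal Gauge Theories with Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove geometric engineering for the five-dimensional $Sp(n)$ and $Spin(N)$ gauge theories with any number of massive flavours. In all degrees, the refined stable pair partition function of the corresponding local Calabi-Yau geometry is a generating series of equivariant indices on moduli spaces of instantons. Almost all of these geometries are non-toric, and the local cubic surface is one of them.
\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the string partition functions of a family of local Calabi-Yau geometries with instanton partition functions of gauge theories with matter.

Such identities are predicted by geometric engineering \cite{KKV, IMS, Nek}. Li, Liu and Zhou \cite{LLZ} treated the toric $A_{N-1}$ fibrations over $\bP^1$. Building on computations of Iqbal--Kashani-Poor, Eguchi--Kanno and Zhou, they expressed the normalized partition function through equivariant indices on the moduli spaces of framed $SU(N)$ instantons, with equivariant parameters satisfying $t_1t_2=1$. The refined vertex and $K$-theoretic Donaldson-Thomas theory later removed this restriction \cite{Taki, NO, Arb, Zhao}.

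These arguments compare two sums over partitions, and for the other classical groups neither sum is available. The threefold is not toric, and the Uhlenbeck space has no analogue of the Gieseker resolution. The instanton partition function is the integral of Nekrasov and Shadchin \cite{NS}. It has been compared in low degrees with conjectural vertex formulas involving orientifold planes \cite{KY, HZ}. The extension of the correspondence to matter and to other gauge groups is also raised in \cite{HS}.

Let $G$ be $Sp(n)$ with $n\geq1$, or $Spin(N)$ with $N\geq7$, and let $N_f\geq 0$ be arbitrary. The corresponding threefold $X$ is built from a ruled surface blown up at $N_f$ points. Our main result, Theorem \ref{thm:Main}, says that its normalized refined partition function is
\begin{equation}\label{eqn:Main}
\hat Z(Q,q,t)=\sum_{k\geq0}Q^{k\beta_0}\,t^{kh^\vee}\,
\chi\Big(\fM(G,k),\bigotimes_{f=1}^{N_f}\Lambda_{-m_f}\bV\Big)(e,\,tq,\,t/q).
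\end{equation}
Here $\fM(G,k)$ is the ADHM moduli stack, $\bV$ is its tautological bundle, and $h^\vee$ is the dual Coxeter number. The Coulomb parameters $e$ and the masses $m_f$ are explicit monomials in $Q$. At $t=1$ the left side generates the numerical stable pair invariants. For $Sp(n)$ with $N_f\leq2n+3$ the moduli spaces of curves are compact, and we obtain all the Gromov-Witten invariants (Corollary \ref{cor:GW}). We do not treat exceptional groups or other matter representations.

The proof has four steps.
\begin{itemize}
\item[Step 1] Introduce sums $H_v$ over vector bundles on $\bP^1$, and determine how the affine Weyl group acts on them.
\item[Step 2] Identify one family of these sums with the indices, using Hall-Littlewood polynomials.
\item[Step 3] Describe perverse coherent sheaves on $X$ as quiver sheaves on $\bP^1$.
\item[Step 4] Twist stable pairs by a compact divisor, count them by the sums $H_v$, and undo the twist by Step 1.
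\end{itemize}

Several of the ideas come from elsewhere. For $N_f=0$, $H_v$ is the monopole formula of \cite{CHZ, CFHM}. Nakajima \cite{Nak} derived such formulas from vanishing cycles on spaces of maps from $\bP^1$. Their relation to quasimaps is studied in \cite{BFK, BT}, and their relation to Hall-Littlewood polynomials in \cite{CHMZ}. Placing different curves at different vertices is suggested in \cite{NW}. Our flavours act as Hecke operators, in accordance with the duality between vortex lines and Wilson lines \cite{AG}. The Hall algebra identities are modelled on \cite{Bri}.

Section \ref{sec:Prelim} defines the two sides of (\ref{eqn:Main}). Sections \ref{sec:Sums}--\ref{sec:Main} carry out the four steps, and Section \ref{sec:Ex} gives examples.

\section{Preliminaries}\label{sec:Prelim}

\subsection{The local Calabi-Yau geometries}
Take a Hirzebruch surface with fibre class $F$ and disjoint smooth rational curves on it, each labelled by an order $r$, as follows.
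\begin{center}\small
\begin{tabular}{lllll}
$G$ & surface & curves & orders & $c$\\ \hline
$Sp(n)$, $n$ odd & $\bF_0$ & $D\in|-K-F|$ & $n$ & $n$\\
$Sp(n)$, $n$ even & $\bF_1$ & $D\in|-K-F|$ & $n$ & $n$\\
$Spin(2n)$ & $\bF_0$ & sections $D,D',D''$ & $n-2,2,2$ & $n-2$\\
$Spin(2n+1)$ & $\bF_1$ & negative section $D$, $D'\in|-K-F|$ & $n-1,2$ & $n-1$
\end{tabular}
\end{center}
Blow up $N_f$ points of $D$ that lie on distinct fibres transversal to these curves. Call the resulting surface $S$ and the exceptional curves $E_f$, and keep the names of the strict transforms. Put
$$L=-K_S-\sum(1-1/r)D_r,$$
where $D_r$ runs over the listed curves. The threefold $\Spec_S\bigoplus_{j\geq0}\cO(\lfloor jL\rfloor)$ is the coarse space of the canonical bundle of the root stack of $S$. It has transversal $A_{r-1}$ singularities along the $D_r$. Let $X$ be its crepant resolution, with projections $\pi:X\to S$ and $p:X\to\bP^1$. Then $X$ is Calabi-Yau. Scaling the canonical bundle gives a $\bC^*$-action for which the volume form has weight one.

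The compact surfaces in $X$ are $S_c\cong S$ and a chain of $r-1$ ruled surfaces over each $D_r$. Number them $S_1,\dots,S_n$ along the Dynkin diagram of $G$, so that $S_1,\dots,S_{c-1}$ lie over $D$. Each $S_i$ is fibred over a rational curve $C_i$, with fibre class $F_i$. The curve $C_i$ is $\bP^1$ for a long root and a double cover $\tilde C$ for a short root. One has $S_i\cdot F_j=-c_{ij}$, where $c_{ij}=\la\alpha_i^\vee,\alpha_j\ra$.

The \emph{degree} of a curve is its degree over $\bP^1$. Let $\beta_0$ be the class of degree one that is orthogonal to all $S_i$ and all $\pi^*E_f$. Define a point $e=(e_1,\dots,e_n)$ of the maximal torus, and the masses, by
\begin{equation}\label{eqn:Variables}
e^{\alpha_i}=Q^{F_i},\qquad m_f=e_cQ^{-E_f}.
\end{equation}
Here $e^{\alpha_i}=e_i/e_{i+1}$ for $i<n$, and $e^{\alpha_n}$ is $e_n^2$, $e_{n-1}e_n$, $e_n$ in types $C$, $D$, $B$ respectively.

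\subsection{String partition functions}
Throughout, $u=-t$ and $\tau=t^2$. We write $[\,\cdot\,]$ for the weight polynomial, which sends the square root of the Lefschetz motive to $u$.

Let $\partial:\bE^0\to\bE^1$ be a map of vector bundles on a smooth quotient stack, and let $Y=\{\partial\varphi=0\}$. Write $T^*Y$ for the critical locus of $\la\psi,\partial\varphi\ra$ on $\bE^0\oplus\bE^{1\vee}$. For a constructible $A\subset T^*Y$, let $[A]_\vir$ be the weight polynomial of the motivic vanishing cycle over $A$, multiplied by $u^{-d}$, where $d$ is the ambient dimension \cite{BBS}. It is unchanged by adding an acyclic complex to $\bE^\bullet$. We use two facts.
\begin{itemize}
\item[(V1)] If $A$ is an open subscheme, then $[A]_\vir$ at $t=1$ is the Euler characteristic of $A$ weighted by the Behrend function \cite{Beh, BBS}.
\item[(V2)] Dimensional reduction \cite{Dav, Kin}: $[T^*Y]_\vir=u^{-\operatorname{vdim}Y}[Y]$.
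\end{itemize}

Let $P_l(X,\beta)$ be the scheme of stable pairs \cite{PT} with compact support, class $\beta$ and Euler characteristic $l$. Proposition \ref{prop:Pairs} realizes it as an open subscheme of some $T^*Y$. Put
$$Z=\sum_{l,\beta}[P_l(X,\beta)]_\vir(-q)^lQ^\beta=\sum_{k\geq0}Z_k,\qquad \hat Z=Z/Z_0,$$
where $Z_k$ is the part of degree $k$. The realization uses an auxiliary divisor, which we take to be the same for all degrees up to a given bound. The theorem shows that $\hat Z$ does not depend on it. At $t=1$ the coefficients of $Z$ are intrinsic by (V1). When $P_l(X,\beta)$ is compact, they are the usual stable pair invariants \cite{Beh}.

\subsection{Equivariant indices}
For $G=Sp(n)$ put
$$\bW=\bC^{2n},\quad \bV=\bC^k,\quad \Gamma=O(\bV),\quad U=S^2\bV.$$
For $G=Spin(N)$ put
$$\bW=\bC^N,\quad \bV=\bC^{2k},\quad \Gamma=Sp(\bV),\quad U=\Lambda^2\bV.$$
Let $\fM(G,k)$ be the quotient by $\Gamma$ of the derived zero locus of the ADHM moment map on $U\oplus U\oplus(\bW\otimes\bV)$. The framed instantons of charge $k$ form an open subset.

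Write $\Omega[A]=\det(1-A)^{-1}$ for an operator $A$, and extend this multiplicatively to formal sums and differences. The Koszul complex gives
\begin{multline}\label{eqn:Index}
\chi\Big(\fM(G,k),\bigotimes_f\Lambda_{-m_f}\bV\Big)(e,t_1,t_2)\\
=\int_\Gamma\Omega\big[(t_1+t_2)U(x)+t\,\bW(e)x-t^2\Lie\Gamma(x)\big]\prod_f\det(1-m_fx)\,dx.
\end{multline}
Here $t^2=t_1t_2$, the integrand is expanded in positive powers of $t_1,t_2,t$, and the integral extracts $\Gamma$-invariants. This is the partition function of \cite{NS}. It is a rational function.

\section{Sums over Vector Bundles on the Projective Line}\label{sec:Sums}

In this section we define the sums $H_v$ and prove their Weyl group symmetry.

\subsection{The sums}
Let $\Lambda_v$ be the set of integer sequences $\lambda_1\geq\dots\geq\lambda_v$. These are the types of the bundles $E_\lambda=\bigoplus\cO(\lambda_a)$. Write $\#_j\lambda$ for the multiplicity of $j$ in $\lambda$, and put
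$$|\lambda|=\sum\lambda_a,\quad\|\lambda\|=\sum|\lambda_a|,\quad
\la\lambda\ra=\sum_{a<b}|\lambda_a-\lambda_b|,\quad b_\lambda=\prod_{j\in\bZ}(\tau;\tau)_{\#_j\lambda},$$
$$\int\psi(\lambda)\,d\lambda=\sum_\lambda\psi(\lambda)\frac{u^{-2\la\lambda\ra}}{b_\lambda},\qquad
h(\lambda,\mu)=u^{\sum_{a,b}|\lambda_a-\mu_b|}.$$
Over a field with $\tau$ elements, and likewise for weight polynomials,
\begin{equation}\label{eqn:Count}
\frac{u^{v^2}}{|\Aut E_\lambda|}=t^v\frac{u^{-2\la\lambda\ra}}{b_\lambda},\qquad
\frac{|\Hom(E_\lambda,E_\mu(-1))|}{u^{\chi(E_\lambda,E_\mu(-1))}}=h(\lambda,\mu).
\end{equation}
Define Hecke operators by
$$(T^\pm(y)\psi)(E)=\sum_jy^ju^{-j(v-j)}\sum_{E'}\psi(E').$$
Here $E'$ runs over the oversheaves (for $T^+$) or subsheaves (for $T^-$) with quotient $\cO_x^{\oplus j}$ at a fixed point $x$. The operators $T^+(y)$ and $T^-(y)$ are adjoint for $d\lambda$.

A \emph{diagram} is a finite tree with a marked vertex $0$. Each vertex $i$ and each edge $e$ carries a curve $C_i$ or $C_e$, equal to $\bP^1$ or $\tilde C$, and $C_e$ covers the curves at its ends. The Cartan matrix has $c_{ij}=-\deg(C_e/C_j)$ for an edge $e=\{i,j\}$. For a rank vector $v=\sum v_i\alpha_i^\vee$ put
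\begin{equation}\label{eqn:H}
H_v=\int u^{\|\lambda^0\|}\prod_{e=\{i,j\}}h(\lambda^i_e,\lambda^j_e)\prod_iz_i^{|\lambda^i|}\,d\lambda^i,
\qquad\lambda^i\in\Lambda_{v_i},
\end{equation}
where $\lambda^i_e=\deg(C_e/C_i)\lambda^i$.

The main example is the affine Dynkin diagram of $G$, with the curves $C_i$ of Section \ref{sec:Prelim} and $C_0=\bP^1$. An edge carries $\tilde C$ if it has a short end, or if $G=Sp(1)$. Let $\delta$ be the null root and $\delta^\vee=\sum a_i^\vee\alpha_i^\vee$ the null coroot.

For this diagram we add flavours. Call the neighbours $j<c$ of $c$ its \emph{left neighbours}. Their edges contribute $h(\lambda^c_e,\mu)$ to (\ref{eqn:H}), where $\mu$ is the union of their types $\lambda^j_e$. From now on this factor is replaced by the result of applying $\prod_fT^-(y_f)$ in its first argument.

Adjoin vectors $\varepsilon_f$ to the root lattice, and write $z^{\alpha_i}=z_i$ and $z^{\varepsilon_f}=1/y_f$. Let $\la\alpha_i^\vee,\varepsilon_f\ra$ be $1$ for $i=c$, $-1$ for a left neighbour, and $0$ otherwise. Then $\la\delta^\vee,\varepsilon_f\ra=0$. Let $\la\Lambda,d\ra$ be the coefficient of $\alpha_0$ in $d$. The Weyl group acts on functions by $z^d\mapsto z^{wd}$, and on rank vectors by $\Lambda-w*v=w(\Lambda-v)$.

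\subsection{Rational summation}
The sums need not converge, and we read them as rational functions. Call the numbers $\lambda^i_a/\deg(C_i/\bP^1)$ \emph{slopes}. Fix the relative order of the slopes and $0$. For each gap between consecutive ones, fix its size if it is below a large constant, and otherwise fix its class modulo $\bZ$. This cuts the range of summation into finitely many pieces.

On each piece the sum is a product of geometric series, one for each large gap. The ratio is $u^az^d$ with $d\neq0$, where $d\geq0$ for a gap above $0$ and $d\leq0$ for a gap below $0$. We sum these series formally. This procedure has three properties.
\begin{itemize}
\item[(R1)] It agrees with the $u$-adic sum whenever the latter converges.
\item[(R2)] Restrict the sum to slopes $>-M$. The result is a Laurent series in $z$. For large integers $M$ it has the form $\sum_a c_aa^M$ with distinct monomials $a$, and the rational sum is $c_1$.
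\item[(R3)] One may sum over a single $\lambda^i$ first.
\end{itemize}
For (R2), note that on one piece the ratios of the gaps below $0$ are distinct, and the truncation bounds the sum of their exponents. For (R3), use separate variables $z_j^+$ and $z_j^-$ for the positive and the negative entries. This gives a rational power series in $z^+$ and $1/z^-$. One may set $z_i^+=z_i^-$ in each coefficient of its expansion in the other variables, and identify the other variables afterwards.

\subsection{Weyl group symmetry}
For $j\geq0$ put
$$\rho_j(y)=\prod_{a=0}^{j-1}(1+u^{j-1-2a}y),\qquad
\kappa_j(z)=\prod_{a=0}^{j-1}\frac1{(1-u^{j-2a}z)(1-u^{j-2a}/z)},$$
and put $\rho_{-j}=1/\rho_j$ and $\kappa_{-j}=1/\kappa_j$. It suffices to prove the next two lemmas when $\tau$ is a prime power.

\begin{lemma}\label{lm:Flop}
For $\lambda\in\Lambda_a$ and $\mu\in\Lambda_b$,
$$T^-_\lambda(y)\,h(\lambda,\mu)=\rho_{a-b}(y)\,T^+_\mu(y)\,h(\lambda,\mu).$$
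\end{lemma}

\begin{proof}
By (\ref{eqn:Count}) both sides count maps $E_\lambda\to E_\mu(-1)$ with at most a simple pole at $x$. Up to a common factor, a map whose residue has rank $r$ is counted on the left with weight
$$\sum_jy^ju^{j^2-j(a+b)}\begin{bmatrix}a-r\\ j-r\end{bmatrix}_\tau
=y^ru^{r^2-r(a+b)}\prod_{i=r}^{a-1}(1+u^{2i+1-a-b}y).$$
On the right its weight is the same with $a$ and $b$ exchanged. The ratio is $\rho_{a-b}(y)$.
\end{proof}

\begin{lemma}\label{lm:Dual}
For $\mu\in\Lambda_s$ let $R_v(z;\mu)=\int_{\Lambda_v}h(\lambda,\mu)z^{|\lambda|}d\lambda$. Then for $0\leq v\leq s$,
$$R_{s-v}(z;\mu)=\kappa_{s-2v}(z)\,z^{|\mu|}R_v(1/z;\mu).$$
\end{lemma}

\begin{proof}
Put $V=E_\mu^\vee(-1)$. By (\ref{eqn:Count}),
$$t^vR_v(z;\mu)=u^{v^2+v|\mu|}\sum_{E=E_\lambda^\vee}(u^{-s}z)^{-\deg E}\frac{|\Hom(E,V)|}{|\Aut E|}.$$
Truncate as in (R2), and sort the maps by their image $E'\subset V$ and their kernel $E''$. Such a pair has weight $\tau^{-\chi(E',E'')}/|\Aut E''|$, and for large $M$ the truncation restricts only $E''$. Twisting $E''$ by $\cO(1)$ shows that the terms with kernel of a given positive rank are multiplied by a nontrivial monomial when $M$ increases by one. By (R2), only the subsheaves $E\subset V$ of rank $v$ contribute.

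The subsheaves with a given saturation contribute the factor
$$\zeta_v=\prod_{j=0}^{v-1}\frac1{(1-u^{2j-s}z)(1-u^{2j+2-s}z)}.$$
Subbundles $E\subset V$ correspond to subbundles $E^\perp(-2)\subset V^\vee(-2)$. Comparing degrees gives
$$t^{s-v}R_{s-v}(z;-\mu)/\zeta_{s-v}=z^{s-2v-|\mu|}\,t^vR_v(z;\mu)/\zeta_v.$$
Finally, $R_{s-v}(z;-\mu)=R_{s-v}(1/z;\mu)$ and $(z/t)^{s-2v}\zeta_{s-v}/\zeta_v=\kappa_{s-2v}(z)$.
\end{proof}

\begin{proposition}\label{prop:Weyl}
\textup{(a)} For any diagram without flavours, if $v$ and $s_i*v$ are nonnegative, then
$$H_{s_i*v}=\kappa_{\la\Lambda-v,\alpha_i\ra}(z_i)\,s_i(H_v).$$

\textup{(b)} For the affine diagram of $G$ with flavours and any Weyl group element $w$, we have $H_{w*0}\neq0$ and
$$H_{w*0+k\delta^\vee}/H_{w*0}=w(H_{k\delta^\vee}).$$
\end{proposition}

\begin{proof}
For integers $a,b$ we have
\begin{equation}\label{eqn:Halves}
|2a-b|=|a-\lfloor b/2\rfloor|+|a-\lceil b/2\rceil|.
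\end{equation}
Hence the factors of (\ref{eqn:H}) that involve $\lambda^i$, including $u^{\|\lambda^0\|}$ when $i=0$, combine into $h(\lambda^i,\mu)z_i^{|\lambda^i|}$. The sequence $\mu$ has length $\delta_{i0}-\sum_{j\neq i}c_{ji}v_j$, and $|\mu|=-\sum_{j\neq i}c_{ij}|\lambda^j|$. So (a) follows from (R3) and Lemma \ref{lm:Dual}.

With flavours the same argument applies to $i\neq c$. A left neighbour sees the modified bundle, and the change in its degree accounts for the action of $s_i$ on $y_f$. For $i=c$, first move the Hecke operators to the left neighbours by Lemma \ref{lm:Flop}. This produces the factors $\rho_{\la v,\varepsilon_f\ra}(y_f)$, and then the argument applies again. In all cases $H_{s_i*v}$ is $s_i(H_v)$ times a nonzero factor that depends only on $i$ and on $v$ modulo $\delta^\vee$. Since $H_0=1$ and $w*0\geq0$, (b) follows by induction on the length of $w$.
\end{proof}

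\section{Partition Functions on Moduli Spaces of Instantons}\label{sec:Index}

In this section we identify $H_{k\delta^\vee}$ with the integral (\ref{eqn:Index}).

\subsection{Hall-Littlewood polynomials}
Let $P_\lambda(x)$, for $\lambda\in\Lambda_v$, be the Hall-Littlewood Laurent polynomials with parameter $\tau$ \cite[Ch.~III]{Mac}. With $\bar x=x^{-1}$ they satisfy
\begin{equation}\label{eqn:Orth}
\int_{GL_v}P_\lambda(x)P_\mu(\bar x)\,\Omega[\tau x\bar x]\,dx=\delta_{\lambda\mu}/b_\lambda,
\end{equation}
where $x\bar x$ stands for $\sum_{a,b}x_a/x_b$. Put $\phi_x(\lambda)=u^{\la\lambda\ra}b_\lambda P_\lambda(x)$. The Pieri rule says that
\begin{equation}\label{eqn:Pieri}
T^\pm(y)\phi_x=\prod_a(1+yx_a^{\pm1})\,\phi_x .
\end{equation}
The $P_\lambda$ form a basis of the symmetric Laurent polynomials. Hence every function with the same eigenvalue for $T^-(y)$ is a multiple of $\phi_x$.

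\begin{lemma}\label{lm:Edge}
Let $\lambda\in\Lambda_v$ and $x'=(x_1,\dots,x_{v-1})$. Then
\begin{align}
\int_{\Lambda_v}h(\lambda,\mu)\phi_x(\mu)\,d\mu&=\Omega[ux+u\bar x]\,\phi_x(\lambda),\label{eqn:Edge}\\
\int_{\Lambda_{v-1}}h(\lambda,\mu)x_v^{|\lambda|-|\mu|}\phi_{x'}(\mu)\,d\mu
&=\Omega[\tau x\bar x-\tau x'\bar x']\,\phi_x(\lambda).\label{eqn:Tail}
\end{align}
\end{lemma}

\begin{proof}
Put $D_j=\#\{a:\lambda_a\geq j\}-\#\{b:\mu_b\geq j\}$. The exponent of $u$ in $h(\lambda,\mu)u^{-\la\lambda\ra-\la\mu\ra}$ is $\sum D_j^2$ in the first sum and $\sum D_j(D_j-1)$ in the second. So both sums converge $u$-adically. By Lemma \ref{lm:Flop} and (\ref{eqn:Pieri}), both are multiples of $\phi_x(\lambda)$.

To find the constants, let all gaps of $\lambda$ tend to infinity. Coefficientwise,
$$u^{-\la\lambda\ra}x^{-\lambda}\phi_x(\lambda)\longrightarrow(1-\tau)^v\prod_{a<b}\frac{1-\tau x_b/x_a}{1-x_b/x_a}.$$
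Write $\mu_a=\lambda_a+d_a$. In the limit the sums over the $d_a$ separate. In the two cases they give
$$\sum_{d\in\bZ}\frac{u^{|d|}x_a^d}{1-\tau}=\Omega[ux_a+u\bar x_a],\qquad
\sum_{d\in\bZ}\frac{\tau^{\max(d,0)}(x_a/x_v)^d}{1-\tau}=\Omega\Big[\frac{x_v}{x_a}+\frac{\tau x_a}{x_v}\Big].$$
These yield the stated constants.
\end{proof}

The same exponents, together with the factor $u^{\|\lambda^0\|}$, show that the sums $H_v$ evaluated below converge $u$-adically. So (R1) applies to them.

\subsection{The two ends of the diagram}

\begin{lemma}\label{lm:Left}
Let $\mu,\nu$ run over $\Lambda_k$. With $k$ and $2k$ variables $x$ respectively,
\begin{align*}
\int u^{\|\mu\|}\phi_x(2\mu)\,d\mu&=\Omega[uS^2x+uS^2\bar x-\tau x\bar x],\\
\iint u^{\|\mu\|}\eta^{|\nu|-|\mu|}\phi_x(\mu\cup\nu)\,d\mu\,d\nu
&=\Omega[u\Lambda^2x+u\Lambda^2\bar x+u\eta x+u\eta^{-1}\bar x-\tau x\bar x].
\end{align*}
\end{lemma}

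\begin{proof}
Consider an auxiliary chain of vertices $1',\dots,v'$ with ranks $1,\dots,v$. Put $\xi_a=\alpha_{a'}+\dots+\alpha_{v'}$ and $x_a=z^{\xi_a}$. We complete the chain to a diagram in two ways.
\begin{itemize}
\item[(i)] The chain carries $\tilde C$, and $v'$ is joined to a vertex $0$ of rank $v$ carrying $\bP^1$.
\item[(ii)] All curves are $\bP^1$, and $v'$ is joined to vertices $0$ and $1$ of ranks $\lceil v/2\rceil$ and $\lfloor v/2\rfloor$.
\end{itemize}
Reflect successively at $v',\dots,1'$, and then at a simple root $\alpha$. In (i) take $\alpha=\alpha_0$. In (ii) take $\alpha=\alpha_1$ for even $v$ and $\alpha=\alpha_0$ for odd $v$, and let $\alpha'$ be the other of these two roots. Each reflection lowers one rank by one. The outcome is the same configuration for $v-1$, on the vertices $2',\dots,v'$.

By Proposition \ref{prop:Weyl}(a), the sum of the auxiliary diagram is therefore a product $\prod_\gamma\kappa_1(z^\gamma)$. We claim that $\gamma$ runs over
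\begin{align*}
\text{(i)}\quad&\xi_a,\quad \alpha+\xi_a+\xi_b\ (a\leq b);\\
\text{(ii)}\quad&\xi_a,\quad\alpha+\xi_a,\quad\alpha+\alpha'+\xi_a+\xi_b\ (a<b).
\end{align*}
The first $v+1$ reflections give $\xi_v,\dots,\xi_1$, followed by $\alpha+2\xi_v$ in (i) and $\alpha+\xi_v$ in (ii). The other roots are the images of the list for $v-1$ under $w=s_{v'}\cdots s_{1'}s_\alpha$. For $a\geq2$,
\begin{align*}
\text{(i)}\quad&w\xi_a=\alpha+\xi_{a-1}+\xi_v,\quad w\alpha=-\alpha-2\xi_v;\\
\text{(ii)}\quad&w\xi_a=\alpha+\xi_{a-1},\quad w\alpha=-\alpha-\xi_v,\quad w\alpha'=\alpha'+\xi_v.
\end{align*}
The claim follows by induction on $v$.

Now take $v=k$, $z_0=1$ in (i), and $v=2k$, $z_1=1/z_0=\eta$ in (ii). By Lemma \ref{lm:Edge}, the auxiliary sum is $\Omega[\tau x\bar x+ux+u\bar x]$ times the left side of the asserted identity. Comparing with the product proves the lemma.
\end{proof}

Put $\hat\psi(x)=\int\psi(\lambda)\phi_x(\lambda)d\lambda$. Let $\mu^\flat$ be obtained from $\mu$ by replacing each entry $a$ with the two entries $\lfloor a/2\rfloor$ and $\lceil a/2\rceil$.

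\begin{lemma}\label{lm:Right}
Let $\mu,\nu$ run over $\Lambda_k$, and suppose that $\hat\psi$ converges $u$-adically. Then
\begin{align}
\int\psi(2\mu)\,d\mu&=\int_{O(\bC^k)}\hat\psi(x)\,\Omega[\tau S^2x]\,dx,\label{eqn:RC}\\
\iint\psi(\mu\cup\nu)\eta^{|\nu|-|\mu|}d\mu\,d\nu
&=\int_{Sp(\bC^{2k})}\hat\psi(x)\,\Omega[\tau\Lambda^2x+u(\eta+\eta^{-1})x]\,dx,\label{eqn:RD}\\
\int\psi(\mu^\flat)\,d\mu&=\int_{Sp(\bC^{2k})}\hat\psi(x)\,\Omega[\tau\Lambda^2x+ux]\,dx.\label{eqn:RB}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\hat\psi=P_\lambda$. By (\ref{eqn:Orth}) and Lemma \ref{lm:Left},
$$\sum_{\mu\cup\nu=\lambda}\frac{u^{\|\mu\|+\la\lambda\ra-2\la\mu\ra-2\la\nu\ra}}{b_\mu b_\nu}\eta^{|\nu|-|\mu|}
=\int_{GL_{2k}}P_\lambda(\bar x)\,\Omega[u(\Lambda^2x+\Lambda^2\bar x+\eta x+\eta^{-1}\bar x)]\,dx.$$
Add $M$ to every entry of $\lambda$ and divide by $u^{kM+|\lambda|/2}$. Replace $\eta$ by $u^{1/2}\eta$ and $x$ by $u^{-1/2}x$. For large $M$ the left side becomes the left side of (\ref{eqn:RD}). The right side becomes
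$$\int_{GL_{2k}}\det(x)^{-M}\Omega[\Lambda^2x]\cdot P_\lambda(\bar x)\,
\Omega[\tau\Lambda^2\bar x+u\eta x+u\eta^{-1}\bar x]\,dx.$$
The first factor is the character of $\mathrm{Pf}^{-M}$ times the polynomial functions on skew forms. These spaces increase to $\bC[GL_{2k}/Sp(\bC^{2k})]$. Letting $M\to\infty$ in each coefficient of $u$, Frobenius reciprocity gives (\ref{eqn:RD}). The same argument, with symmetric forms, the determinant and a shift by $2M$, gives (\ref{eqn:RC}).

For (\ref{eqn:RB}) we use the symplectic vanishing integral of Rains--Vazirani and Venkateswaran \cite{RV, Ven}:
$$\int_{Sp(\bC^{2k})}\frac{P_\lambda(x)\,\Omega[\tau\Lambda^2x]}{\det(1-\tau x^2)}\,dx
=\begin{cases}\prod_j(\tau^2;\tau^2)_{\#_j\nu}^{-1},&\lambda=\nu\cup\nu,\\0,&\text{otherwise}.\end{cases}$$
Multiply the integrand by $\det(1+ux)$ and apply the Pieri rule. Record $\lambda$ by the monomial $\prod_j\xi_j^{\#_j\lambda}$ in new variables $\xi_j$, and sum over all $k$ and $\lambda$. The right sides of (\ref{eqn:RB}) then have generating function $\prod_jJ(\xi_j,u\xi_{j-1})$, where
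$$J(a,b)=\sum_{i,d}\frac{a^{2i-d}b^d}{(\tau^2;\tau^2)_i}\begin{bmatrix}2i\\d\end{bmatrix}_\tau
=\frac{(-ab;\tau)_\infty}{(a^2;\tau^2)_\infty(b^2;\tau^2)_\infty}.$$
This classical identity holds because the two sides agree at $b=0$, and each has equal $\tau$-derivatives in $a$ and $b$. So the generating function is
$$\prod_j(-u\xi_j\xi_{j-1};\tau)_\infty/(\xi_j^2;\tau)_\infty.$$
Since $\la\mu^\flat\ra-2\la\mu\ra=\sum_{j\text{ odd}}(\#_j\mu)^2$, Euler's identities give the same generating function for the left sides.
\end{proof}

\subsection{Identification with the index}

\begin{proposition}\label{prop:Index}
Put $z_i=e^{\alpha_i}$ for $i\neq0$, $z^\delta=-q$ and $m_f=e_cy_f$. Then
$$H_{k\delta^\vee}=\chi\Big(\fM(G,k),\bigotimes_f\Lambda_{-m_f}\bV\Big)(e,\,tq,\,t/q).$$
\end{proposition}

\begin{proof}
For $Sp(n)$ all ranks equal $k$. For $Spin(N)$ the end vertices have rank $k$ and the others have rank $2k$. We regard the two edges of a fork as one edge attached to the union of its two types. In type $B$ we use (\ref{eqn:Halves}) to attach the last edge to $(\lambda^n)^\flat$. Then the sum is a chain of kernels $h$ between equal ranks.

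Apply Lemma \ref{lm:Right} at the end of the chain away from $0$, with $\eta=e_n$ in type $D$. This inserts $\phi_x$, which we move along the chain. A factor $z_i^{|\lambda^i|}$ rescales its argument. By (\ref{eqn:Edge}) the successive edges contribute $\Omega[u(e_j+e_j^{-1})x]$, where $j=n,\dots,1$ in type $C$, $j=n-1,\dots,2$ in type $D$, and $j=n,\dots,2$ in type $B$. The Hecke operators meet $\phi_{e_cx}$, and by (\ref{eqn:Pieri}) they contribute $\prod_f\det(1+m_fx)$.

At the other end, Lemma \ref{lm:Left} contributes $\Omega[u(z^\delta+z^{-\delta})U(x)-\tau x\bar x]$, together with $\Omega[u(e_1+e_1^{-1})x]$ in types $B$ and $D$. Since $\bV\otimes\bV=U\oplus\Lie\Gamma$, we obtain
$$H_{k\delta^\vee}=\int_\Gamma\Omega\big[u(z^\delta+z^{-\delta})U(x)+u\,\bW(e)x-\tau\Lie\Gamma(x)\big]\prod_f\det(1+m_fx)\,dx.$$
Substituting $u=-t$ and $x\mapsto-x$ gives (\ref{eqn:Index}).
\end{proof}

\section{Relationship between Perverse Sheaves and Quiver Sheaves}\label{sec:Quiver}

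In this section we show that a heart in the derived category of $X$ has moduli stack of the form $T^*Y$, where $Y$ is counted by the summands of $H_v$.

\subsection{Perverse coherent sheaves}
Modulo fibres, $L$ is a positive multiple of $D$, so it is relatively semiample. Hence
$$\varpi:X\to X_1=\Spec_{\bP^1}p_*\cO_X$$
is a projective crepant morphism with fibres of dimension at most one, and $R\varpi_*\cO_X=\cO_{X_1}$. It contracts $\bigcup S_i$ to a section $\Sigma$.

Let $\Per={}^0\!\Per(X/X_1)$. We recall the following from \cite[\S3]{VdB}.
\begin{itemize}
\item An object of $\Per$ has only cohomology sheaves $H^{-1}$ and $H^0$, and $\varpi_*H^{-1}=0$. A sheaf lies in $\Per$ exactly when its $R^1\varpi_*$ vanishes.
\item The simple objects over a point with scheme-theoretic fibre a curve $C$ are $\omega_C[1]$ and the sheaves $\cO(-1)$ on the components of $C_{\rm red}$.
\item There is a vector bundle $\cP$ that is a local projective generator. It identifies $\Per$ with the coherent modules over $\Pi=p_*\mathcal End(\cP)$.
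\end{itemize}
The construction of $\cP$ can be performed $\bC^*$-equivariantly. Let $\cB\subset\Per$ consist of the objects with compact support. They are the $\Pi$-modules that are coherent over $\cO_{\bP^1}$.

For $i\neq0$, let $\cN_i\subset\cB$ be the category of sheaves on $S_i$ whose derived direct image on $C_i$ vanishes. For $i\neq c$ it is equivalent to $\operatorname{Coh}(C_i)$, by pulling back and twisting by the relative $\cO(-1)$.

For $i=c$ it is the category of modules over the even Clifford algebra of the conic bundle \cite{Kuz}, that is, of parabolic sheaves on $\bP^1$. In particular it is hereditary. Its torsion free objects are the kernels of surjections
\begin{equation}\label{eqn:Parabolic}
p^*E_\lambda\otimes\cO(-1)\big(\textstyle\sum E_f\big)\longrightarrow\bigoplus_f\cO_{E_f}(-1)^{\oplus j_f},
\end{equation}
where $\cO(-1)$ comes from the Hirzebruch surface. We call $\lambda$ their type. Restriction to a horizontal curve is exact on $\cN_i$. Up to a twist, the kernel of (\ref{eqn:Parabolic}) restricts on $D'$ and $D''$ to the pullback of $E_\lambda$. On $D$ it restricts to a Hecke modification of that pullback at the points $D\cap E_f$.

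The divisor $\Theta=\sum_{i\neq0}a_i^\vee S_i$ restricts to the fundamental cycle on a general fibre of $p$. Hence $\varpi_*\cO(-\Theta)$ is the ideal of $\Sigma$. Also $-\Theta$ is $\varpi$-nef, and so $\varpi$-generated. It follows that $\Theta=\varpi^{-1}(\Sigma)$ as schemes and $R\varpi_*\cO_\Theta=\cO_\Sigma$. Let $\cN_0\cong\operatorname{Coh}(\bP^1)$ consist of the objects $\omega_\Theta\otimes p^*A(1)[1]$. Points of $\bP^1$ go to simple objects, so $\cN_0\subset\cB$. By duality, $Rp_*$ sends this object to $A(-1)$. Every simple object over $\Sigma$ lies in some $\cN_i$.

\subsection{Extension groups}
Orient the affine diagram so that each vertex is a source or a sink. For $A\in\cN_i$ and an edge $e$ at $i$, write $A_e$ for the restriction or pullback of $A$ to $C_e$.

\begin{lemma}\label{lm:Ext}
The $\cN_i$ can be linearized, and their degrees normalized, so that the following holds. For $A\in\cN_i$ and $A'\in\cN_j$, the complex $\RHom_X(A,A')$ has only the weights $0$ and $-1$. Its part of weight $0$ is
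$$\begin{cases}\RHom_{\cN_i}(A,A'),&i=j,\\
\RHom_{C_e}(A_e,A'_e(-1))[-1],&e:i\to j,\\
0,&\text{otherwise}.\end{cases}$$
\end{lemma}

\begin{proof}
Serre duality exchanges $A$ with $A'$ and weight $a$ with $-1-a$.

For $i=j$, the Koszul resolution of the divisor $S_i$ or $\Theta$ gives two pieces. One is $\RHom_{\cN_i}(A,A')$, of weight $0$, and the other is the Serre dual piece. For distinct $i,j\neq0$ the surfaces are disjoint or meet transversally in $C_e$. In the second case we get the stated complex, twisted by a line bundle on $C_e$.

For $i=0\neq j$, let $A_0$ be the sheaf on $\bP^1$ corresponding to $A$. Resolving $\omega_\Theta$ by $\cO\to\cO(\Theta)$ gives $\RHom_{S_j}(p^*A_0(1),A'(-\Theta))[-1]$. If $j$ is not adjacent to $0$, then $\cO(-\Theta)|_{S_j}$ is pulled back from $C_j$, and this complex vanishes. Otherwise $\cO(-\Theta)|_{S_j}$ differs by a pullback from $\cO(C_e)$. Here $C_e$ is a $\bC^*$-fixed section if $j\neq c$, and $C_e=D$ if $j=c$. Since $A'$ has no direct image, we again get the stated complex up to a twist.

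The group $\bC^*$ acts trivially on each $C_e$, so each of these complexes has a single weight. The diagram is a tree. Working outward from $0$, we can therefore shift the linearizations to make all these weights $0$, and shift the degrees to make all the twists $\cO(-1)$.

For $Sp(n)$ the last edge has $\deg(C_e/C_n)=2$, so the last shift of degrees could a priori be a half-integer. The proof of Lemma \ref{lm:Classes} shows that it is an integer.
\end{proof}

\subsection{Quiver sheaves}
A \emph{quiver sheaf} $M$ consists of objects $A_i\in\cN_i$ and maps $\varphi_e:(A_i)_e\to(A_j)_e(-1)$ for $e:i\to j$. The stack of the $A_i$ is smooth. On any open part of finite type, the stack $Y$ of quiver sheaves is thus of the kind considered in Section \ref{sec:Prelim}. A point of $T^*Y$ is a quiver sheaf together with an element of $\Ext^2(M,M)^*$. Explicitly, such an element is a collection of maps $\varphi^*_e:(A_j)_e\to(A_i)_e(-1)$ satisfying the moment map equations.

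\begin{proposition}\label{prop:Equiv}
The category $\cB$ is equivalent to the category of pairs $(M,\varphi^*)$, compatibly with flat families. Under this equivalence $Rp_*V=A_0(-1)$.
\end{proposition}

\begin{proof}
Write $V\la a\ra$ for $V$ with its weights raised by $a$. We say that the linearized simple objects over $\Sigma$ have weight $0$. By Lemma \ref{lm:Ext}, their projective covers have composition factors only in weights $\geq0$.

\'Etale locally on $\bP^1$ we can write $\cP=\bigoplus\cP_a\la a\ra$, where the simple quotients of $\cP_a$ have weight $0$. There are no equivariant maps $\cP_a\la a\ra\to\cP_b\la b\ra$ for $a<b$. So the filtration by the partial sums is canonical, and hence global. Replace $\cP$ by the sum of its graded pieces, shifted back to weight $0$. Then $\Pi=\bigoplus_{a\geq0}\Pi_a$, and the objects of weight $0$ are the $\Pi_0$-modules.

Every coherent $\Pi_0$-module $M$ is filtered by objects of the $\cN_i$. This is clear in finite length. A nonzero torsion free $M$ has a simple quotient over every point of $\bP^1$. By semicontinuity it has a nonzero map to a torsion free object $A$ of rank one in some $\cN_i$. Choose $A$ minimal among such objects containing the image. Every simple quotient of $A$ lies in $\cN_i$, so the map is onto. Now use induction on the rank.

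Lemma \ref{lm:Ext} then shows that $M$ is canonically an extension of a direct sum of objects at the sources by a direct sum of objects at the sinks. The extension class is a collection $(\varphi_e)$. So the $\Pi_0$-modules are the quiver sheaves.

By the same lemma, the groups $\Ext^*_\Pi(\Pi_0,A)$, for simple $A$ of weight $0$, have only the weights $0$ and $-1$. So the left ideal $\Pi_{>0}$ is locally presented by projectives generated in degree one. This means $\Pi_{>0}=\Pi\otimes_{\Pi_0}\Pi_1$, so $\Pi$ is the tensor algebra of $\Pi_1$ over $\Pi_0$. A $\Pi$-module is therefore a $\Pi_0$-module $M$ with a map $\Pi_1\otimes M\to M$. Serre duality gives natural isomorphisms
$$\Hom_{\Pi_0}(\Pi_1\otimes M,M')=\Ext^1_X(M,M'\la1\ra)^{\bC^*}=\Ext^2_{\Pi_0}(M',M)^*.$$
All these constructions work over a base, since the top group $\Ext^2$ commutes with base change.

Finally, $\cO_X$ corresponds to a locally projective module generated in degree zero. Hence $Rp_*V$ depends only on $M$, and it equals $A_0(-1)$.
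\end{proof}

An object has a class $(v,d)$, where $v$ is its rank vector and $d$ is its degree. For a torsion free object,
$$d=\sum|\lambda^i|\alpha_i-\sum j_f\varepsilon_f,$$
with $j_f$ as in (\ref{eqn:Parabolic}). The sheaves $\cO_{F_i}(-1)$, $\cO_{E_f}(-1)$ and $\cO_x$ have rank $0$ and degrees $\alpha_i$, $\varepsilon_f$ and $\delta$. By Lemma \ref{lm:Ext} and Proposition \ref{prop:Equiv},
\begin{equation}\label{eqn:Euler}
\chi(V,V')=\la v,d'\ra-\la v',d\ra,\qquad\chi(V)=\la\Lambda,d\ra.
\end{equation}
On a general fibre $X_s$ of $p$, the object $V$ has Euler characteristic $v_0$ and cycle $\sum_{i\neq0}(v_i-a_i^\vee v_0)\,S_i\cap X_s$.

\begin{lemma}\label{lm:Classes}
A compactly supported one-dimensional sheaf of class $\beta$, degree $k$ and Euler characteristic $l$ has class $(k\delta^\vee,d)$, where
$$z^d=Q^{\beta-k\beta_0}(-q)^l$$
under the substitution $z_i=Q^{F_i}$ $(i\neq0)$, $y_f=Q^{-E_f}$, $z^\delta=-q$.
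\end{lemma}

\begin{proof}
The rank is read off on $X_s$. It remains to show that $(\delta^\vee,0)$ is the class with $\beta=\beta_0$ and $l=0$. By (\ref{eqn:Euler}) it has $l=0$ and is orthogonal to the $S_i$.

Put $\hat E=\pi^*E_f$. We check that $\chi(V\otimes^L\cO_{\hat E})=0$ when $V\in\cN_i$ has class $(\alpha_i^\vee,0)$. For $i\neq0$ the restriction of $V$ to $\hat E$ is zero or $\cO_{\bP^1}(-1)$. For $i=0$, Riemann-Roch gives $(\Theta\hat E^2-\Theta^2\hat E)/2$, and both intersection numbers equal $-a_c^\vee$. So the class is orthogonal to $\hat E$, as required.

This argument also applies if the entries of $\lambda^n$ are half-integers. For $G=Sp(n)$, let $B\subset S$ be a minimal section of the Hirzebruch surface that avoids the blown up points. The sheaf $\cO_B$ has $v_n=1$. Hence the entries of $\lambda^n$ are congruent modulo $\bZ$ to the coefficient of $F_n$ in $B-\beta_0$. By the inverse Cartan matrix, this coefficient is
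$$-\tfrac12\big(nK_S\cdot B+(n-1)D\cdot B\big).$$
It equals $(n+1)/2$ on $\bF_0$ and $n/2$ on $\bF_1$. So it is an integer, by our choice of surface.
\end{proof}

\section{String Partition Functions as Equivariant Indices}\label{sec:Main}

In this section we count stable pairs by the sums $H_v$ and prove the main theorem.

\subsection{Framed objects}
Add to a quiver sheaf a section $\sigma\in H^0(A_0(-1))$. This gives a stack $Y^{\rm fr}$ of the same kind as $Y$. A point of $T^*Y^{\rm fr}$ is called a \emph{framed object}. It carries an additional map $\sigma^*:A_0\to\cO(-1)$, which enters the moment map equation at $0$. By Proposition \ref{prop:Equiv}, the closed substack $\sigma^*=0$ parametrizes pairs $(V,\sigma)$ with $V\in\cB$ and $\sigma:\cO_X\to V$.

Let $\cT\subset\cB$ be the torsion class of finite length objects whose $H^0$ is zero-dimensional. Call a framed object \emph{stable} if it has no nonzero subobject in $\cT$, and its quotient by the subobject generated by $\sigma$ lies in $\cT$. Let $\mathsf P_v=\sum_d[\text{stable objects of class }(v,d)]_\vir z^d$.

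At a general point of $\bP^1$, a stable object is a cyclic representation of the framed preprojective algebra of a simply laced affine diagram. The scheme of these representations is smooth, and $\sigma^*$ vanishes on it by \cite[Ch.~2]{NakBook} and the McKay correspondence. Since $\sigma^*$ takes values in a line bundle, it vanishes on every stable object and on all its infinitesimal deformations.

We use the motivic integral identity of Kontsevich and Soibelman \cite{KS}, proved in \cite{Le}, in its form for stacks \cite{Bu}. Let $A'$ and $A''$ be constructible sets of objects of classes $(v',d')$ and $(v'',d'')$, at most one of them framed. Let $A$ be the set of extensions with subobject in $A'$ and quotient in $A''$. If each object of $A$ has a unique such subobject, then
\begin{equation}\label{eqn:Hall}
[A]_\vir=u^{\la v',d''\ra-\la v'',d'\ra}[A']_\vir[A'']_\vir,
\end{equation}
where the rank $v$ of a framed object is replaced by $v-\Lambda$ in the exponent. The exponent is the difference between the dimensions of the attracting and repelling directions in the smooth ambient stack, and (\ref{eqn:Euler}) computes it. We multiply generating series, graded by rank, according to the rule (\ref{eqn:Hall}).

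\begin{proposition}\label{prop:Wall}
There are nonzero power series $g_v(z)$, depending only on $v$ modulo $\delta^\vee$, such that $\mathsf P_v=g_v\,t^{\sum v_i}H_v$.
\end{proposition}

\begin{proof}
Consider the objects whose torsion free quotient has all slopes $>-M$. This condition is the vanishing of an $H^1$ at each vertex, so it is open and is preserved by quotients and extensions. In each class these objects form a stack of finite type.

Let $\mathsf A_M$ and $\mathsf S_M$ be the generating series of the torsion free ones, framed and unframed respectively. By (V2), (\ref{eqn:Count}) and (\ref{eqn:Parabolic}), the rank $v$ part of $\mathsf A_M$ is $t^{\sum v_i}$ times the truncation of $H_v$ in (R2). Indeed, the choice of the surjection (\ref{eqn:Parabolic}) gives the operators $T^-(y_f)$.

Let $\mathsf P^\circ$ be the series of the torsion free framed objects that are generically generated by $\sigma$. In bounded rank they are generically generated by paths of bounded length applied to $\sigma$, so their slopes are bounded below. Bound the rank, and take $M$ large. Saturating the subobject generated by $\sigma$ gives
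\begin{equation}\label{eqn:APS}
\mathsf A_M=\mathsf P^\circ\,\mathsf S_M.
\end{equation}
Twisting by $\cO_{\bP^1}(-1)$ shows that each part of $\mathsf S_M$ of positive rank is multiplied by a nontrivial monomial in $z$ when $M$ increases by one. The part of rank zero is $1$. So (R2) and (\ref{eqn:APS}) give $\mathsf P^\circ_v=t^{\sum v_i}H_v$.

Let $\mathsf g$ be the series of the finite length objects with no nonzero subobject in $\cT$. Consider the truncated framed objects with no nonzero subobject in $\cT$. Taking the maximal finite length subobject shows that their series is $\mathsf g\,\mathsf A_M$. Each of them also has a unique stable framed subobject whose quotient has no nonzero subobject in $\cT$. So their series equals $\mathsf P\,\mathsf g\,\mathsf S_M$.

By (\ref{eqn:APS}), $\mathsf P=\mathsf g\,\mathsf P^\circ\mathsf g^{-1}$. This conjugation multiplies $\mathsf P^\circ_v$ by a series that depends only on the functional $\la v-\Lambda,\cdot\ra$, and $\la\delta^\vee,\cdot\ra=0$.
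\end{proof}

\subsection{Stable pairs}
Fix a bound $k_0$ on the degree. Choose an effective combination of the $S_i$ whose negative is very ample on a general fibre $X_s$, and let $\Delta$ be $k_0+1$ times this divisor. To a stable pair $\cO_X\to\mathcal F$ we attach the sheaf with section
$$V=\big(\cO_X\oplus\mathcal F(-\Delta)\big)/\cO_X(-\Delta),\qquad\sigma:\cO_X\to V.$$
It is an extension of $\cO_\Delta$ by $\mathcal F(-\Delta)$. Let $(v_\Delta,d_\Delta)$ be the class of $\cO_\Delta$.

\begin{proposition}\label{prop:Pairs}
For $k\leq k_0$, this construction is an open immersion of the moduli scheme of stable pairs of degree $k$ into $T^*Y^{\rm fr}$. Its image consists of the stable objects of rank $v_\Delta+k\delta^\vee$.
\end{proposition}

\begin{proof}
The sheaf $V$ has no zero-dimensional subsheaf, and $\sigma$ has zero-dimensional cokernel. Hence $R^1\varpi_*V=0$, so $V\in\cB$, and $V$ has no nonzero subobject in $\cT$. On $X_s$ the kernel of $\sigma$ is $I(-\Delta)$, where $I$ is an ideal of colength $k$. Its $H^1$ vanishes by the choice of $\Delta$. So $\sigma$ is generically surjective in $\Per$, and $(V,\sigma)$ is stable.

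Conversely, let $(V,\sigma)$ be stable of the stated rank. The cokernel of $\cO_X\to H^0(V)$ is zero-dimensional, so $H^0(V)|_{X_s}$ is the structure sheaf of a subscheme $\Xi$. The sheaf $A=H^{-1}(V)|_{X_s}$ has no sections, so it is pure and $\chi(A)\leq0$. Let $C$ be its cycle. Then $\Xi$ has divisorial part $\Delta_s+C$, where $\Delta_s=\Delta\cap X_s$, and
$$k+\chi(\cO_{\Delta_s})=\chi(\cO_\Xi)-\chi(A)\geq\chi(\cO_{\Delta_s+C})
=\chi(\cO_{\Delta_s})-\Delta_s\cdot C-\tfrac12C^2.$$
We have $C^2\leq0$, and $-\Delta_s\cdot C>k$ unless $C=0$. So $A=0$. Then $H^{-1}(V)[1]$ is a subobject in $\cT$, and it vanishes.

Thus $V$ is a sheaf with no zero-dimensional subsheaf, and the image of $\sigma$ is the structure sheaf of a subscheme with divisorial part $\Delta$. Since $\cO_\Delta$ has depth two, the surjection from this image to $\cO_\Delta$ extends uniquely to $V$. Its kernel, twisted by $\cO(\Delta)$, is a stable pair. This proves bijectivity on points.

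To compare deformations, take a smooth projective compactification $\bar X$. It is rational, so $H^1(\cO_{\bar X})=0$. We have maps of deformation functors
$$\operatorname{Def}(\cO\to\mathcal F)\longrightarrow\operatorname{Def}(V,\sigma)\longrightarrow\operatorname{Def}(I^\bullet),
\qquad I^\bullet=[\cO_{\bar X}\to V](\Delta)\cong[\cO_{\bar X}\to\mathcal F].$$
The composite is an isomorphism by \cite[Theorem 2.7]{PT}. Since $\Ext^1(V,\cO)=H^2(V)^*=0$, the module $\Hom(I^\bullet(-\Delta),\cO)$ is generated by the canonical map, over any Artinian base. Its cone recovers $(V,\sigma)$. So the second arrow is injective, and the first is an isomorphism. Stable objects have no nontrivial automorphisms, and $\sigma^*$ vanishes on their deformations. The map is therefore \'etale and injective.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:Main}
Let $G=Sp(n)$ with $n\geq1$, or $G=Spin(N)$ with $N\geq7$, and let $N_f\geq0$. With the change of variables \textup{(\ref{eqn:Variables})} and $t_1=tq$, $t_2=t/q$, we have
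$$\hat Z(Q,q,t)=\sum_{k\geq0}Q^{k\beta_0}(t_1t_2)^{kh^\vee/2}\,
\chi\Big(\fM(G,k),\bigotimes_{f=1}^{N_f}\Lambda_{-m_f}\bV\Big)(e,t_1,t_2).$$
The rational functions on the right are expanded first in the $Q^{F_i}$ and then in $q$.
\end{theorem}

\begin{proof}
Regard $\Delta$ as an element of the coroot lattice by $S_i\mapsto\alpha_i^\vee$. Let $w$ be the translation in the affine Weyl group with $wd=d+\la\Delta,d\ra\delta$. Restriction to $X_s$ gives
$$v_\Delta=\Delta-\tfrac12\Delta_s^2\,\delta^\vee=w*0.$$
Twisting a one-dimensional sheaf of class $\beta$ by $\cO(-\Delta)$ adds $-\Delta\cdot\beta$ to its Euler characteristic. Since $\Delta\cdot\beta_0=0$, this changes its degree $d$ to $wd$. So Proposition \ref{prop:Pairs} and Lemma \ref{lm:Classes} give
$$\mathsf P_{w*0+k\delta^\vee}=z^{d_\Delta}\,w(Q^{-k\beta_0}Z_k),\qquad k\leq k_0.$$
On the other hand, $\sum_{i\geq0} a_i^\vee=h^\vee$, so Propositions \ref{prop:Wall} and \ref{prop:Weyl}(b) give
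$$\mathsf P_{w*0+k\delta^\vee}=t^{kh^\vee}\,w(H_{k\delta^\vee})\,\mathsf P_{w*0}.$$
Clear the denominator of $w(H_{k\delta^\vee})$ and apply $w^{-1}$. We obtain
$$Z_k=Q^{k\beta_0}t^{kh^\vee}H_{k\delta^\vee}Z_0.$$
Proposition \ref{prop:Index} completes the proof.
\end{proof}

In particular, each $Z_k/Z_0$ is a rational function of $q$, $t$ and the fibre classes. After division by $Q^{k\beta_0}$, it is invariant under the Weyl group of $G$ acting on $e$ with the masses fixed.

\begin{corollary}\label{cor:GW}
Let $G=Sp(n)$ and $N_f\leq2n+3$. Then the disconnected Gromov-Witten partition function of $X$, with genus parameter $g_s$ and divided by its part of degree zero, equals
$$\sum_{k\geq0}Q^{k\beta_0}\,\chi\Big(\fM(G,k),\bigotimes_f\Lambda_{-m_f}\bV\Big)(e,q,q^{-1}),
\qquad q=\exp(\sqrt{-1}\,g_s).$$
\end{corollary}

\begin{proof}
Here $L=D/n+F$ and $L\cdot D=(2n+4-N_f)/n>0$. So $L$ is ample by the Nakai criterion. All compact curves of $X$ then lie in $\bigcup S_i$, and the moduli spaces are compact. By (V1) and \cite{Beh}, $Z|_{t=1}$ is the usual stable pair series. Pardon \cite{Par} proved that the Gromov-Witten and stable pair series agree under this change of variables, for any compact space of cycles in a Calabi-Yau threefold. Now set $t=1$ in Theorem \ref{thm:Main}.
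\end{proof}

\section{Rank $1$ Examples}\label{sec:Ex}

For $G=Sp(1)$, the threefold is the canonical bundle of $\bF_0$ blown up at $N_f$ points of a curve in $|2B+F|$. Here $\beta_0=B-F$, $e^2=Q^F$ and $m_f=eQ^{-E_f}$. For $N_f=5$ the surface is a cubic.

Since $O(\bC)=\{\pm1\}$, the degree one term of $\hat Z$ is
$$\frac{Q^{B-F}\,t^2}{2(1-t_1)(1-t_2)}\sum_\pm\frac{\prod_f(1\mp m_f)}{(1\mp te)(1\mp t/e)}.$$
For each product of an odd number of masses, the term of lowest order in $e$ has coefficient
$$\frac{-q}{(1-tq)(1-q/t)}.$$
This is the contribution of an isolated rational curve. For $N_f=5$ we find in this way the $5+10+1$ lines of degree one. Ten more lines lie in fibres.

The last line is $D=2B+F-\sum E_f$, which has degree two. The coefficient of $m_1\cdots m_5$ in the term $k=2$ is an integral over the identity component of $O(\bC^2)$. Its lowest order in $e$ comes from the residues at $x=te^{\pm1}$. They give the monomial $Q^D$ with the same coefficient as above, so all $27$ lines appear.

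For $N_f=6$ the curve $D$ is a $(-2)$-curve in $S$, and it moves in an affine line in $X$. There is now also a residue at $x=0$. The total is the previous coefficient multiplied by $-t$, which is the virtual weight polynomial of the affine line.

\end{document}
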